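\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{thm}{Theorem}
\newtheorem{qst}{Question}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\B}{\mathcal{B}}
\newcommand{\s}{\mathcal{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Cal}{\mathcal{C}al}
\newcommand{\ZQ}{Z_{\mathbb{Q}}}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Every separable unital Banach algebra is a Calkin algebra}
\author{Claude}
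\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46B03, 46B28, 47L10}

\begin{abstract}
For every separable unital Banach algebra $A$, real or complex, we construct a separable reflexive Banach space $X_A$ whose Calkin algebra is isometrically isomorphic to $A$. This applies in particular to all separable unital $C^*$-algebras. The density assumption is optimal: for every uncountable cardinal $\kappa$, some unital Banach algebra of density $\kappa$ is not isomorphic to the Calkin algebra of any Banach space.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a Banach space, $\LL(X)$ its algebra of bounded operators and $\mathcal{K}(X)$ the ideal of compact ones. The quotient $\Cal(X)=\LL(X)/\mathcal{K}(X)$ is the Calkin algebra of $X$. The realization problem, recorded in Tarbard's thesis \cite{T}, asks which unital Banach algebras are of this form.

Argyros and Haydon \cite{AH} realized the scalar field, and Tarbard \cite{T} the convolution algebra $\ell_1(\N_0)$. Motakis, Puglisi and Zisimopoulou \cite{MPZ} proved that $C(K)$ is a Calkin algebra whenever $K$ is a countable compact metric space, and Motakis \cite{M} extended this, isometrically, to all compact metric spaces. Further examples are certain algebras of diagonal operators \cite{MPT}, infinite dimensional reflexive algebras \cite{MPB} and the unitization of $\mathcal{K}(c_0)$ \cite{MP}. Recently Liu and Shen realized all bounded inverse limits of sequences of finite dimensional unital algebras under quotient maps \cite{LS1}, a class which contains $\ell_\infty$ and $H^\infty$, as well as triangular algebras whose radical is the dual of a separable space \cite{LS2}. The recent preprint \cite{R} constructs a real reflexive space with one dimensional Calkin algebra. In the negative direction, Horv\'ath and Kania \cite{HK} found algebras of density continuum which are not Calkin algebras of separable spaces. A.~Acuaviva and P.~Acuaviva \cite{AA} found an algebra of large density which is not a Calkin algebra at all.

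Each of the positive results concerns a particular class of algebras. None of them covers, for instance, the CAR algebra or the Cuntz algebras. We solve the problem for all separable algebras.

\begin{thm}\label{a}
Let $A$ be a separable unital Banach algebra, real or complex. There exist a separable reflexive Banach space $X_A$, a dense unital subalgebra $A_0$ of $A$ and a unital homomorphism $a\mapsto T_a$ from $A_0$ to $\LL(X_A)$ with the following properties.
\begin{itemize}
\item[(i)] The operators $T_a+K$, with $a\in A_0$ and $K$ compact, are dense in $\LL(X_A)$.
\item[(ii)] The map $a\mapsto[T_a]$ extends to an isometric algebra isomorphism of $A$ onto $\Cal(X_A)$.
\end{itemize}
\end{thm}

It is natural to ask whether separability can be relaxed to a weaker bound on the density, such as $\aleph_1$ or the continuum. It cannot.

\begin{thm}\label{b}
For every uncountable cardinal $\kappa$ there is a unital Banach algebra of density $\kappa$ which is not isomorphic to the Calkin algebra of any Banach space.
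\end{thm}

We do not use the Bourgain--Delbaen method. Being reflexive, our spaces are not $\mathcal{L}_\infty$-spaces, unlike those of \cite{MPZ} and \cite{M}. The space $X_A$ is the diagonal of a sum $Z$ of normed spaces $(V,\rho_n)$, in the sense of \cite{DFJP} and \cite{AF}. The algebra $A_0$ acts on each summand, with norms that approach the norm of $A$ as $n\to\infty$, and the coordinate maps are compact on the diagonal. As in \cite{M}, only a dense subalgebra acts on the space, and the correct norm appears modulo the compact operators. To obtain compact operators that commute with $A_0$ and approximate the identity, we adapt the translation device of Willis \cite{W}.

The norming set of $Z$ also uses several known ideas. These are the coding of \cite{MR} and \cite{GM}, invariance under a semigroup \cite{GM2}, special functionals that depend on coded vectors \cite{AMa}, $\ell_p$-convex combinations of functionals \cite{DM}, and the constraint of rapidly growing weights \cite{OS,AMo,M}. Two features of the way they are combined drive the proof. First, we use $\ell_{p_j}$-combinations with $p_j\to1$, so that \emph{every} bounded block sequence satisfies the upper estimates usually reserved for rapidly increasing sequences. Second, each term of a special functional almost annihilates the whole orbit of its coded vector. The case $A=\mathbb{R}$ of Theorem \ref{a} is due to \cite{R}, where a stronger hereditary statement is proved; that result is not used here.

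There are five sections. Section \ref{prelim} constructs the norms $\rho_n$ and fixes the parameters. Section \ref{space} defines $X_A$ and proves that it is reflexive. In Section \ref{operators} we show that every operator is approximated by the $T_a$ in a suitable seminorm, and in Section \ref{calkin} we deduce Theorem \ref{a}. Section \ref{conseq} contains applications, the proof of Theorem \ref{b} and two questions.

\section{Preliminaries}\label{prelim}

The scalar field $\K$ is $\mathbb{R}$ or $\mathbb{C}$, and $\N=\{1,2,\ldots\}$. Units of Banach algebras have norm one, and $B_X$ is the closed unit ball of $X$. Until the end of Section \ref{calkin}, $A$ is a fixed separable unital Banach algebra.

\subsection{A filtration of the algebra}

Fix a dense sequence $(a_k)_k$ in $A$. For $d\geq0$ let $F_d$ be the span of $1$ and the products $a_{k_1}\cdots a_{k_r}$ with $k_1+\cdots+k_r\leq d$. Each $F_d$ is finite dimensional, and $A_0=\bigcup_dF_d$ is a dense subalgebra. For $a\in A_0$ put $\deg a=\min\{d:a\in F_d\}$, so that $\deg(ab)\leq\deg a+\deg b$. For $n\in\N$ set
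\[\B_n=\{a\in A_0:\ 2^{(\deg a)/n}\|a\|\leq1\}.\]
Clearly $1\in\B_n\subset\B_{n+1}$ and $\B_n\B_n\subset\B_n$.

\begin{lemma}\label{net}
For all $n\in\N$ and $\e>0$ there is a finite set $G\subset A_0$ with $\B_n\subset G+\e\B_{n+1}$.
\end{lemma}

\begin{proof}
Choose $d$ with $2^{-d/(n(n+1))}\leq\e$. The members of $\B_n$ of degree greater than $d$ belong to $\e\B_{n+1}$. The others lie in the unit ball of $F_d$. Take for $G$ a finite $\e2^{-d/(n+1)}$-net of this ball that contains $0$.
\end{proof}

We make $A^*$ a left $A$-module by $(b\varphi)(a)=\varphi(ab)$, and we define norms on $A^*$ by
\[|\varphi|_n=\sup_{a\in\B_n}|\varphi(a)|.\]
Then $|\varphi(1)|\leq|\varphi|_n\leq|\varphi|_{n+1}\leq\|\varphi\|$, and $|b\varphi|_n\leq|\varphi|_n$ for $b\in\B_n$. By Lemma \ref{net}, the unit ball of $|\cdot|_{n+1}$ is totally bounded for $|\cdot|_n$.

\subsection{A scale of norms}

Let $V$ be the space of Lipschitz functions $\psi:(-\infty,1]\to A^*$ that vanish on $(-\infty,0]$. The algebra $A$ acts on $V$ pointwise. This action commutes with the translations $(\tau_s\psi)(u)=\psi(u-s)$, $s\geq0$. Put $\alpha_n=n/(2n+2)$ and $\theta_n=2^{4^n}$, and define norms on $V$ by
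\[\rho_n(\psi)=\sup_{u<v\leq1}e^{-\theta_nv}\,\frac{|\psi(v)-\psi(u)|_n}{(v-u)^{\alpha_n}}.\]

\begin{lemma}\label{scale}
The following hold.
\begin{itemize}
\item[(i)] $\sum_n\rho_n(\psi)<\infty$ for every $\psi\in V$.
\item[(ii)] $\rho_n(b\psi)\leq\rho_n(\psi)$ for $b\in\B_n$, and $\rho_n(\tau_s\psi)\leq e^{-\theta_ns}\rho_n(\psi)$. Moreover $\rho_n(\psi-\tau_s\psi)\to0$ as $s\to0$.
\item[(iii)] The unit ball of $\rho_{n+1}$ is totally bounded for $\rho_n$. In particular $(V,\rho_n)$ is separable.
\item[(iv)] For every $a\in A$ there is a sequence $(\psi_n)_n$ in $V$ such that $\rho_n(a\psi_n)\geq\|a\|$ and $\limsup_n\sum_k\rho_k(\psi_n)\leq1$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\psi$ have Lipschitz constant $L$. For $u<v$ and $0<v\leq1$,
\[\|\psi(v)-\psi(u)\|\leq L\min\{v-u,v\}\leq L(v-u)^{\alpha_n}v^{1/2}.\]
Hence $\rho_n(\psi)\leq L\theta_n^{-1/2}$, which gives (i).

The two inequalities in (ii) follow from the definition. The increment of $\psi-\tau_s\psi$ on $[u,v]$ has norm at most $2L\min\{s,v-u\}$. Thus $\rho_n(\psi-\tau_s\psi)\leq2Ls^{1/2}$ for $s\leq1$.

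For (iii) put $C=e^{\theta_{n+1}}$. Every $\psi$ in the unit ball of $\rho_{n+1}$ satisfies $|\psi(v)-\psi(u)|_{n+1}\leq C(v-u)^{\alpha_{n+1}}$ and $|\psi(v)|_{n+1}\leq C$. By the Arzel\`a--Ascoli theorem this ball is totally bounded for the norm $\sup_v|\psi(v)|_n$. Let $\chi$ be a difference of two of its members with $\sup_v|\chi(v)|_n\leq\e$, and put $\eta=\alpha_n/\alpha_{n+1}<1$. Then
\[|\chi(v)-\chi(u)|_n\leq\min\{2\e,\,2C(v-u)^{\alpha_{n+1}}\}\leq2\e^{1-\eta}C^\eta(v-u)^{\alpha_n}.\]
So $\rho_n(\chi)\leq2\e^{1-\eta}C^\eta$, and (iii) follows.

For (iv) choose $\varphi\in A^*$ of norm one with $\varphi(a)=\|a\|$, so that $|a\varphi|_n\geq\|a\|$ for all $n$. Let $r_k$ be the analogue of $\rho_k$ for scalar functions, and let $h_n(u)=\min\{\max\{u,0\},1/\theta_n\}$. We have
\[r_n(h_n)\geq e^{-1}\theta_n^{\alpha_n-1},\qquad r_k(h_n)\leq\min\{\theta_n^{\alpha_k-1},\theta_k^{-1/2}\}.\]
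Since $\alpha_n-\alpha_{n-1}=1/(2n(n+1))$ and $\theta_{n+1}=\theta_n^4$,
\[\sum_{k\neq n}\frac{r_k(h_n)}{r_n(h_n)}\leq en\theta_n^{-1/(2n(n+1))}+e\theta_n\sum_{k>n}\theta_k^{-1/2}\longrightarrow0.\]
The functions $\psi_n=h_n\varphi/r_n(h_n)$ have the required properties.
\end{proof}

\subsection{The semigroup, the parameters and the coding}

Let $Z_{00}$ be the space of finitely supported sequences $z=(z(n))_{n\in\N}$ in $V$. The algebra $A_0$ and the translations act on $Z_{00}$ coordinatewise. For an interval $E\subset\N$, let $P_E$ be the projection onto the coordinates in $E$. We write $P_n=P_{[1,n]}$ and $Q_n=I-P_n$. A vector $z$ is \emph{supported in} $E$ if $P_Ez=z$, and a functional $f$ is supported in $E$ if $f\circ P_E=f$. We write $z>n$ or $f>n$ when this holds with $E=(n,\infty)$. We write $E<E'$ if $\max E<\min E'$. A \emph{block sequence} is a sequence of vectors supported in successive finite intervals.

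Set
\[\s=\{P_E\tau_sb:\ E\text{ a nonempty interval},\ s\geq0,\ b\in\B_{\min E}\}\cup\{0\}.\]
The three factors commute, and $\min(E\cap E')=\max\{\min E,\min E'\}$ whenever $E$ and $E'$ meet. Hence $\s$ is a semigroup. It contains $I$, and its members commute with every $P_E$.

Put $m_j=2^{2^j}$, $q_1=2$, $n_j=m_j^{q_j}$ and $q_{j+1}=n_j$. Let $p_j$ be the exponent conjugate to $q_j$. We shall use that $m_j\geq4$, that $m_{j+1}=m_j^2$, and that
\begin{equation}\label{param}
n_j^{1/q_j}=m_j,\qquad n_j^{-1/p_j}=\frac{m_j}{n_j}\leq\frac1{m_j},\qquad n_j^{1/q_i}\leq2\quad(i>j).
\end{equation}

By Lemma \ref{scale}(iii), $V$ has a countable $\mathbb{Q}$-linear subspace that is dense for every $\rho_n$. Let $\ZQ$ consist of the members of $Z_{00}$ with all coordinates in this subspace. A \emph{marked vector} is a pair $\xi=(z,E)$, where $E$ is a finite interval and $z\in\ZQ$ is supported in $E$. Consider the countable set of tuples $(j;\xi_1,\ldots,\xi_k)$, where $j$ is odd, $k\geq0$ and the $\xi_l=(z_l,E_l)$ are marked vectors. Fix an injection $\sigma$ from this set into the even positive integers such that
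\begin{equation}\label{coding}
\sigma(j;\xi_1,\ldots,\xi_k)>\max\{2n_j^2,\max E_1,\ldots,\max E_k\}.
\end{equation}

\section{The space $X_A$}\label{space}

We define sets $W_j$, $j\in\N\cup\{\infty\}$, of functionals on $Z_{00}$. For even $j$ we also define a subset $W_j^\flat$ of $W_j$, whose members are called \emph{flat}. We write $W_{>\ell}=\bigcup_{\ell<j\leq\infty}W_j$ and $W=W_{>0}$.

A sequence $(f_k)_{k=1}^d$ is \emph{$j$-admissible} if $d\leq n_j$ and there are finite intervals $E_1<\cdots<E_d$ such that each $f_k$ is supported in $E_k$, belongs to $W_{>j}$ and, if $k>1$, belongs to $W_{>\max E_{k-1}}$.

\begin{definition}\label{norming}
The set $W_\infty$ consists of the functionals $z\mapsto\phi(z(n))$, where $n\in\N$ and $\phi$ is a linear functional on $V$ with $|\phi|\leq\rho_n$. The sets $W_j$ and $W_j^\flat$ are the smallest ones that satisfy the following two rules. In both of them
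\begin{equation}\label{node}
f=\frac14\sum_{k=1}^d\la_kf_k,\qquad\text{where }\|\la\|_{p_j}\leq1.
\end{equation}
\begin{itemize}
\item[(i)] If $j$ is even and $(f_k)_{k=1}^d$ is $j$-admissible, then $f\in W_j$. If in addition $\|\la\|_\infty\leq m_j/n_j$, then $f\in W_j^\flat$.
\item[(ii)] Let $j$ be odd, $d\leq n_j$, and let $\xi_k=(z_k,E_k)$, $k\leq d$, be marked vectors with $E_1<\cdots<E_d$. Suppose that each $f_k$ is supported in $E_k$ and satisfies
\[f_k\in W^\flat_{\sigma(j;\xi_1,\ldots,\xi_{k-1})}\qquad\text{and}\qquad\sup_{M\in\s}|f_k(Mz_k)|\leq\frac1{n_j}.\]
Then $f\in W_j$.
\end{itemize}
\end{definition}

By \eqref{coding}, the sequence in rule (ii) is $j$-admissible as well. So every $f\in W_j$ with $j<\infty$ has the form \eqref{node} with $(f_k)_k$ $j$-admissible. Replacing $\la$ by any other vector in the unit ball of $\ell_{p_j}^d$ gives another member of $W_j$. By induction on $W$ we mean induction on the number of applications of the rules.

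\begin{lemma}\label{invariant}
Each of the sets $W_j$ and $W_j^\flat$ is invariant under $f\mapsto f\circ M$, for every $M\in\s$. Moreover $|f(z)|\leq\sum_n\rho_n(z(n))$ for all $f\in W$ and $z\in Z_{00}$.
\end{lemma}

\begin{proof}
For $W_\infty$ the invariance follows from Lemma \ref{scale}(ii). If $f$ is given by \eqref{node}, replace each $f_k$ by $f_k\circ M$ and keep the coefficients, intervals and marked vectors. The last condition of rule (ii) persists because $\s$ is a semigroup. The inequality also follows by induction, since $|\la_k|\leq1$ and the $E_k$ are disjoint.
\end{proof}

Let $Z$ be the completion of $Z_{00}$ under the norm $\|z\|=\sup_{f\in W}|f(z)|$. On $Z_{00}$ we have
\begin{equation}\label{sandwich}
\max_n\rho_n(z(n))\leq\|z\|\leq\sum_n\rho_n(z(n)).
\end{equation}
The members of $\s$ extend to contractions on $Z$, and $P_n\to I$ strongly. For $a\in A_0$ and $n\geq0$, a suitable multiple of $Q_na$ belongs to $\s$. Together with Lemma \ref{scale}(ii) and \eqref{sandwich}, this gives
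\begin{equation}\label{tails}
\|Q_na\|_{\LL(Z)}\leq2^{(\deg a)/(n+1)}\|a\|,\qquad\|Q_n\tau_s\|_{\LL(Z)}\leq\sum_{k>n}e^{-\theta_ks}.
\end{equation}
In particular $A_0$ acts on $Z$ by bounded operators. Also $\tau_s\to I$ strongly as $s\to0$.

\begin{definition}
For $\psi\in V$ let $\Delta\psi=(\psi,\psi,\ldots)$. This is an element of $Z$ by Lemma \ref{scale}(i) and \eqref{sandwich}. The space $X=X_A$ is the closure of $\Delta(V)$ in $Z$.
\end{definition}

The space $X$ is separable, and it is invariant under $A_0$ and the translations. We denote by $T_a$ the restriction of $a\in A_0$ to $X$.

\begin{lemma}\label{compact}
For every $n$ the operator $P_n|_X:X\to Z$ is compact. For every $s>0$ the operator $\tau_s|_X$ is compact.
\end{lemma}

\begin{proof}
If $\|\Delta\psi\|\leq1$, then $\rho_{k+1}(\psi)\leq1$ for all $k$. By Lemma \ref{scale}(iii), each $P_{\{k\}}|_X$ is therefore compact. The second statement follows from the first and \eqref{tails}.
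\end{proof}

The next estimates hold for arbitrary block sequences.

\begin{lemma}\label{upper}
Let $(z_t)_{t=1}^N$ be a block sequence in $B_Z$ with $N\leq n_j$, and put $z=\sum_tz_t$.
\begin{itemize}
\item[(i)] $|f(z)|\leq4$ for every $f\in W_{>j}$.
\end{itemize}
If $z$ is supported in $[j,\infty)$, then the following hold as well.
\begin{itemize}
\item[(ii)] If $h\leq j$ and $f=\frac14\sum_k\la_kf_k\in W_h$ is as in \eqref{node}, then $|f(z)|\leq\frac14\|\la\|_\infty\|z\|+m_h$.
\item[(iii)] $\|z\|\leq\frac43m_j$.
\item[(iv)] If $j\geq2$, then $\|z\|\leq\max\{2m_{j-1},\ \sup_{f\in W_j}|f(z)|\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $z_t$ be supported in $J_t$, where $J_1<\cdots<J_N$. We prove (i) by induction on $W$. For $f\in W_\infty$ we have $|f(z)|\leq1$. Let $f=\frac14\sum_k\la_kf_k\in W_i$ with $j<i<\infty$, and let $(E_k)_k$ be the associated intervals. Let $K_t$ be the set of those $k$ for which $E_k$ meets $J_t$ and no other $J_r$. Let $K$ be the set of those $k$ for which $E_k$ meets at least two of the $J_r$. Then $|K|<N$.

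Put $\mu_t=\|\la|_{K_t}\|_{p_i}$. The functional $\frac14\sum_{k\in K_t}\la_kf_k$ belongs to $\mu_tW_i$ and vanishes on $z_r$ for $r\neq t$. So its value at $z$ has modulus at most $\mu_t$. For $k\in K$ we have $|f_k(z)|\leq4$ by the inductive hypothesis. H\"older's inequality and \eqref{param} give
\[|f(z)|\leq\sum_t\mu_t+\sum_{k\in K}|\la_k|\leq2N^{1/q_i}\leq4.\]

For (ii) let $k_0$ be the first index with $\max E_{k_0}\geq j$; if there is none, then $f(z)=0$. For $k<k_0$ we have $f_k(z)=0$. For $k>k_0$ we have $f_k\in W_{>j}$, so $|f_k(z)|\leq4$. Thus $|f(z)|\leq\frac14|\la_{k_0}|\|z\|+\|\la\|_1$, and $\|\la\|_1\leq n_h^{1/q_h}=m_h$.

By (i) and (ii), $\|z\|\leq\max\{4,\frac14\|z\|+m_j\}$, which proves (iii). Likewise
\[\|z\|\leq\max\Big\{4,\ \tfrac14\|z\|+m_{j-1},\ \sup_{f\in W_j}|f(z)|\Big\},\]
which proves (iv).
\end{proof}

For a bounded set $\Omega\subset Z$ put
\[\beta_\ell(\Omega)=\sup\{|f(z)|:\ z\in\Omega,\ f\in W_{>\ell},\ f>\ell\},\qquad\beta(\Omega)=\lim_\ell\beta_\ell(\Omega).\]
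The limit exists because the sequence is decreasing.

\begin{lemma}\label{detect}
If $\beta(\Omega)=0$, then $\sup_{z\in\Omega}\|Q_nz\|\to0$.
\end{lemma}

\begin{proof}
The numbers $\gamma_n=\sup_{z\in\Omega}\|Q_nz\|$ decrease to some limit $\gamma$. Let $n\geq\ell$, $z\in\Omega$ and $f\in W$. If $f\in W_{>\ell}$, then $|f(Q_nz)|\leq\beta_\ell(\Omega)$ by Lemma \ref{invariant}. Otherwise $f=\frac14\sum_k\la_kf_k\in W_h$ with $h\leq\ell$. The first $f_k$ with $\max E_k>n$ satisfies $|f_k(Q_nz)|\leq\gamma_n$. The earlier ones vanish on $Q_nz$. The later ones belong to $W_{>n}$ and are supported beyond $n$. Hence
\[\gamma_n\leq\max\big\{\beta_\ell(\Omega),\ \tfrac14\gamma_n+\tfrac14m_\ell\beta_n(\Omega)\big\}.\]
Letting $n\to\infty$, and then $\ell\to\infty$, we obtain $\gamma\leq\gamma/4$.
\end{proof}

\begin{proposition}\label{reflexive}
The space $X$ is reflexive. A bounded sequence $(x_t)_t$ in $X$ is weakly null if and only if $\lim_t\|P_nx_t\|=0$ for every $n$.
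\end{proposition}

\begin{proof}
We first show that the decomposition of $Z$ is shrinking, that is, $\|\phi\circ Q_n\|\to0$ for every $\phi\in Z^*$. If not, there are $\de>0$ and an infinite block sequence $(z_t)_t$ in $B_Z$ with $\re\phi(z_t)\geq\de$. Lemma \ref{upper}(iii) gives $\de n_j\leq\frac43m_j\|\phi\|$ for all $j$, contrary to \eqref{param}. Together with Lemma \ref{compact}, this proves the second assertion.

Next we show that the decomposition is boundedly complete. If not, there is a block sequence $(z_t)_t$ with bounded partial sums and $\inf_t\|z_t\|>0$. By Lemma \ref{detect}, $\beta(\{z_t:t\in\N\})>\eta$ for some $\eta>0$. Fix an even $j$. Restricting functionals to intervals, we find $t_1<\cdots<t_{n_j}$ and a $j$-admissible sequence $(f_k)_{k=1}^{n_j}$ with $|f_k(z_{t_k})|>\eta$ and $f_k(z_t)=0$ for $t\neq t_k$. Suitable coefficients of modulus $m_j/n_j$ in \eqref{node} give $\|\sum_{t\leq t_{n_j}}z_t\|\geq\eta m_j/4$. This is impossible for large $j$.

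Now let $(x_t)_t$ be bounded in $X$. By Lemma \ref{compact} we may assume that $(P_nx_t)_t$ converges for every $n$. By bounded completeness there is $x\in Z$ such that the limits are $P_nx$. As the decomposition is shrinking, $x_t\to x$ weakly, and hence $x\in X$.
\end{proof}

\section{Operators on the space $X_A$}\label{operators}

For $T\in\LL(X)$ put $\beta(T)=\beta(T(B_X))$. This is a seminorm on $\LL(X)$, dominated by the operator norm. Our aim is to show that the operators $T_a$ are $\beta$-dense in $\LL(X)$.

\begin{proposition}\label{betanorm}
An operator $T\in\LL(X)$ is compact if and only if $\beta(T)=0$. Thus $\beta$ induces a norm on $\Cal(X)$, dominated by the quotient norm.
\end{proposition}

\begin{proof}
If $T$ is compact, then $\beta(T)\leq\lim_n\|Q_nT\|=0$. If $\beta(T)=0$, then $\|Q_nT\|\to0$ by Lemma \ref{detect}. So $T$, viewed as a map into $Z$, is the limit of the operators $P_nT$, and these are compact by Lemma \ref{compact}.
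\end{proof}

We first estimate the vectors on which an operator will be tested. For even $i$, an \emph{$i$-exact vector} is a vector $u=(2m_i)^{-1}\sum_{t=1}^{n_i}z_t$, where $(z_t)_t$ is a block sequence in $B_Z$ supported in $[i,\infty)$.

\begin{lemma}\label{exact}
If $u$ is $i$-exact, then $\|u\|\leq2/3$. If $g\in W_h^\flat$ with $h\neq i$, then $|g(u)|\leq2/m_{\min\{h,i\}}$.
\end{lemma}

\begin{proof}
The first claim is Lemma \ref{upper}(iii). If $h>i$, then $|g(u)|\leq2/m_i$ by Lemma \ref{upper}(i). If $h<i$, then Lemma \ref{upper}(ii) gives
\[|g(u)|\leq\frac{m_h}{4n_h}\|u\|+\frac{m_h}{2m_i}\leq\frac1{m_h}.\qedhere\]
\end{proof}

\begin{lemma}\label{dependent}
Let $j\geq3$ be odd, and let $\xi_k=(u_k,E_k)$, $k\leq n_j$, be marked vectors with $E_1<\cdots<E_{n_j}$. Suppose that each $u_k$ is $i_k$-exact, where $i_k=\sigma(j;\xi_1,\ldots,\xi_{k-1})$. Then $\|\sum_ku_k\|\leq2m_{j-1}$.
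\end{lemma}

\begin{proof}
Put $u=\sum_ku_k$, which is supported in $[j,\infty)$. By Lemma \ref{upper}(iv) it suffices to show that $|g(u)|\leq2$ for $g\in W_j$. Write $g=\frac14\sum_{l\leq d}\la_lg_l$ as in rule (ii), with marked vectors $\xi'_1,\ldots,\xi'_d$. Let $r$ be the least index with $\xi'_r\neq\xi_r$, and put $r=d+1$ if there is none.

For $l<r$ the functional $g_l$ is supported in $E_l$, so $|g_l(u)|=|g_l(u_l)|\leq1/n_j$. If $r\leq d$, then $|g_r(u)|\leq4$ by Lemma \ref{upper}(i). For $l>r$ we have $g_l\in W^\flat_{h}$ with $h=\sigma(j;\xi'_1,\ldots,\xi'_{l-1})$. Since $\sigma$ is injective, $h$ differs from every $i_k$. By Lemma \ref{exact} and \eqref{coding}, $|g_l(u_k)|\leq1/n_j^2$ for all $k$. Altogether $|g(u)|\leq\frac14(1+4+1)$.
\end{proof}

A \emph{test sequence} is a sequence $(f_t,x_t)_{t\in\N}$ such that $f_t\in W_{>t}$, $f_t>t$, and $(x_t)_t$ is a weakly null sequence in $B_X$. Its subsequences are again test sequences.

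\begin{definition}\label{separated}
Let $\ell\in\N$, $\e>0$, and let $\F\subset\LL(X)$ be finite. A finite or infinite sequence $(f_t,x_t)_t$ in $W\times B_X$ is \emph{$(\ell,\e,\F)$-separated} if there are finite intervals $\{\ell\}=J_0<J_1<J_2<\cdots$ and vectors $z_t\in\ZQ\cap B_Z$ such that, for every $t\geq1$:
\begin{itemize}
\item[(i)] $f_t$ and $z_t$ are supported in $J_t$, and $f_t\in W_{>\max J_{t-1}}$;
\item[(ii)] $\|x_t-z_t\|\leq\e2^{-t}$;
\item[(iii)] $\sum_{r<t}\big(|f_r(Sx_t)|+|f_t(Sx_r)|\big)\leq\e2^{-t}$ for all $S\in\F$.
\end{itemize}
\end{definition}

\begin{remark}\label{extend}
A separated sequence of length $t-1\geq0$ stays separated, with the same earlier intervals and vectors, if we append any sufficiently late term $(f,x)$ of any test sequence. Indeed, along a test sequence both $f(Sx_r)$ and $f_r(Sx)$ tend to zero, and so does $\|P_nx\|$ for $n=\max J_{t-1}$. We then approximate $Q_nx$ by some $z_t>n$ in $\ZQ\cap B_Z$, and choose $J_t>J_{t-1}$ to contain the supports of $f$ and $z_t$.
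\end{remark}

\begin{lemma}\label{witness}
Let $T\in\LL(X)$ and suppose that $\de=\inf_{a\in A_0}\beta(T-T_a)>0$. There is a test sequence such that $f_t(Tx_t)\to\de/16$ and $f_t(T_ax_t)\to0$ for every $a\in A_0$.
\end{lemma}

\begin{proof}
Fix $d\in\N$. Let $\mathcal{E}$ be the finite dimensional space spanned by $T$ and the $T_a$ with $a\in F_d$. Let $L\subset\mathcal{E}^*$ be the set of functionals of the form $S\mapsto\lim_tf_t(Sx_t)$, where $(f_t,x_t)_t$ is a test sequence along which all these limits exist. The set $L$ is bounded and balanced. We claim that
\begin{equation}\label{half}
\sup_{\Gamma\in L}|\Gamma(S)|\geq\tfrac12\beta(S)\qquad(S\in\mathcal{E}).
\end{equation}
To see this, choose $f_t\in W_{>t}$ with $f_t>t$, and $y_t\in B_X$, such that $f_t(Sy_t)\to\beta(S)$. By reflexivity we may assume that $y_t\to y$ weakly. Then $(f_t,\frac12(y_t-y))_t$ is a test sequence, and $f_t(Sy)\to0$. A further subsequence defines a member of $L$ that proves \eqref{half}.

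Define $\Lambda\in\mathcal{E}^*$ by $\Lambda(T_a+cT)=c\de/2$. Then $|\Lambda|\leq\beta/2$ on $\mathcal{E}$. By \eqref{half} and the separation theorem, $\Lambda$ lies in the closed convex hull of $L$.

Let $\F$ consist of $T$ and the operators $T_a$, where $a$ runs through a basis of $F_d$. Let $0<\e<1/3$. For a sufficiently large even $i>d$ there are $\Gamma_1,\ldots,\Gamma_{n_i}\in L$, repetitions allowed, whose average is within $\e$ of $\Lambda$ at each $S\in\F$. By Remark \ref{extend} there is an $(i,\e,\F)$-separated sequence $(g_r,y_r)_{r=1}^{n_i}$ with $|g_r(Sy_r)-\Gamma_r(S)|\leq\e$ for $S\in\F$. Put
\[f=\frac{m_i}{4n_i}\sum_rg_r,\qquad x=\frac1{2m_i}\sum_ry_r.\]
Then $f\in W_i$ and $f>d$. The vector $x$ is within $\e$ of an $i$-exact vector, so $\|x\|\leq1$ and $\|P_dx\|\leq\e$. Moreover
\[|f(Sx)-\tfrac18\Lambda(S)|\leq\e\qquad(S\in\F).\]
If $\e$ is small enough, the pair $(f_d,x_d)=(f,x)$ therefore satisfies
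\[\|P_dx_d\|\leq\frac1d,\qquad\Big|f_d(Tx_d)-\frac{\de}{16}\Big|\leq\frac1d,\qquad|f_d(T_ax_d)|\leq\frac{\|a\|}d\quad(a\in F_d).\]
By Proposition \ref{reflexive}, $(f_d,x_d)_d$ is the required test sequence.
\end{proof}

The next lemma passes from $A_0$ to the whole semigroup $\s$.

\begin{lemma}\label{orbit}
Under the assumptions of Lemma \ref{witness} there is an infinite $(1,1,\{T\})$-separated sequence $(f_t,x_t)_t$, with associated vectors $(z_t)_t$, such that $\re f_t(Tx_t)\geq\de/20$ for all $t$ and
\begin{equation}\label{six}
\sum_t|f_t(Mz_t)|\leq6\qquad(M\in\s).
\end{equation}
\end{lemma}

\begin{proof}
Start with the test sequence of Lemma \ref{witness}. For every $n$,
\[\lim_t\sup_{b\in\B_n}|f_t(bx_t)|=0.\]
This follows from Lemma \ref{net}, because $\|f_t\circ b'\|\leq1$ whenever $b'\in\B_{n+1}$ and $t\geq n$. Using this, Remark \ref{extend} and \eqref{tails}, we choose recursively a $(1,1,\{T\})$-separated subsequence, which we relabel, and numbers $1=s_0>s_1>\cdots>0$. We require that $\re f_t(Tx_t)\geq\de/20$ and that
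\begin{itemize}
\item[(a)] $|f_t(bx_t)|\leq2^{-t}$ for $b\in\B_{\max J_{t-1}}$;
\item[(b)] $\|f_t\circ\tau_s\|\leq2^{-t}$ for $s\geq s_{t-1}$;
\item[(c)] $\|\tau_sz_t-z_t\|\leq2^{-t}$ for $s\leq s_t$.
\end{itemize}
At step $t$, conditions (a) and (b) hold for all late terms. The number $s_t$ is chosen after $z_t$.

Let $M=P_E\tau_sb$ with $b\in\B_{\min E}$. Only the indices $t\geq1$ for which $J_t$ meets $E$ contribute to \eqref{six}. Set aside the first of these, the last one if it exists, and the index with $s_t<s<s_{t-1}$ if there is one. Each contributes at most $1$.

For any remaining $t$ we have $J_t\subset E$ and $\min E\leq\max J_{t-1}$. Hence $b\in\B_{\max J_{t-1}}$, $\|P_{J_t}b\|\leq1$ and $f_t(Mz_t)=f_t(\tau_sbz_t)$. If $s\geq s_{t-1}$, this has modulus at most $2^{-t}$ by (b). If $s\leq s_t$, its modulus is at most
\[|f_t(bx_t)|+\|z_t-x_t\|+\|\tau_sz_t-z_t\|\leq3\cdot2^{-t}.\]
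Summing over $t$ gives \eqref{six}.
\end{proof}

\begin{theorem}\label{dense}
For every $T\in\LL(X)$ we have $\inf_{a\in A_0}\beta(T-T_a)=0$.
\end{theorem}

\begin{proof}
Suppose that the infimum is $\de>0$, and take $f_t$, $x_t$, $z_t$ and $J_t$ from Lemma \ref{orbit}. Note that $\max J_{t-1}\geq t$. Fix an odd $j\geq3$. We define successive finite sets $G_1,\ldots,G_{n_j}\subset\N$ and marked vectors $\xi_k=(u_k,E_k)$ by recursion.

Given $\xi_1,\ldots,\xi_{k-1}$, put $i_k=\sigma(j;\xi_1,\ldots,\xi_{k-1})$. Choose $G_k$ beyond the previous sets, with $|G_k|=n_{i_k}$ and $\min G_k\geq i_k$. Let $E_k$ be the smallest interval containing all $J_t$ with $t\in G_k$, and set
\[u_k=\frac1{2m_{i_k}}\sum_{t\in G_k}z_t,\qquad g_k=\frac{m_{i_k}}{4n_{i_k}}\sum_{t\in G_k}f_t.\]
The vector $u_k$ is $i_k$-exact and belongs to $\ZQ$. The sequence $(f_t)_{t\in G_k}$ is $i_k$-admissible, so $g_k\in W_{i_k}^\flat$. Both $u_k$ and $g_k$ are supported in $E_k$. Since the members of $\s$ preserve supports, \eqref{six} gives
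\[|g_k(Mu_k)|\leq\frac1{8n_{i_k}}\sum_{t\in G_k}|f_t(Mz_t)|\leq\frac1{n_j}\qquad(M\in\s).\]
Thus rule (ii) applies, and $g=\frac{m_j}{4n_j}\sum_kg_k$ belongs to $W_j$.

Consider the vector
\[x=\sum_{k=1}^{n_j}\frac1{2m_{i_k}}\sum_{t\in G_k}x_t\in X.\]
We have $\|x-\sum_ku_k\|\leq1$, so $\|x\|\leq2m_{j-1}+1$ by Lemma \ref{dependent}. Expand $g(Tx)$ as a combination of the numbers $f_r(Tx_t)$. All coefficients lie in $[0,1]$. By Definition \ref{separated}(iii), the terms with $r\neq t$ contribute at most $1$ in modulus. The coefficients of the terms with $r=t$ add up to $m_j/32$. Consequently
\[\frac{\de m_j}{640}-1\leq\re g(Tx)\leq\|T\|(2m_{j-1}+1).\]
As $m_j=m_{j-1}^2$, this fails for large odd $j$.
\end{proof}

\section{The Calkin algebra of the space $X_A$}\label{calkin}

It remains to compute the norm of $[T_a]$. This is where the translations are needed: they provide compact operators on $X$ that can replace the projections $P_n$, which do not leave $X$ invariant.

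\begin{proposition}\label{isometry}
For every $a\in A_0$ we have $\beta(T_a)=\|[T_a]\|=\|a\|$.
\end{proposition}

\begin{proof}
Take $(\psi_n)_n$ from Lemma \ref{scale}(iv). Then $\limsup_n\|\Delta\psi_n\|\leq1$. By the Hahn--Banach theorem there is $f_n\in W_\infty$, supported in $\{n\}$, with
\[f_n(T_a\Delta\psi_n)=\rho_n(a\psi_n)\geq\|a\|.\]
Hence $\|a\|\leq\beta(T_a)\leq\|[T_a]\|$.

For the reverse inequality fix $j\in\N$ and $\e>0$, and put $N=n_j$. Each $P_k|_X$ is compact and $\tau_s\to I$ strongly, so $\|P_k(I-\tau_s)|_X\|\to0$ as $s\to0$. Using this and \eqref{tails} alternately, choose $s_1,\ldots,s_N>0$ and $j=k_0<k_1<\cdots<k_N$ such that
\[\|P_{k_{r-1}}(I-\tau_{s_r})|_X\|\leq\e,\qquad\|Q_{k_r}\tau_{s_r}\|\leq\e\qquad(1\leq r\leq N).\]
The operator $H=N^{-1}\sum_r\tau_{s_r}|_X$ is compact by Lemma \ref{compact}.

Let $x\in B_X$ and put $z_r=P_{(k_{r-1},k_r]}(I-\tau_{s_r})x$. Then $(I-\tau_{s_r})x$ is within $2\e$ of $z_r+Q_{k_r}x$. Therefore $(I-H)x$ is within $2\e$ of
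\[w=\frac1N\sum_{r=1}^N(z_r+Q_{k_r}x).\]
The $z_r$ form a block sequence supported beyond $j$, with $\|z_r\|\leq2$. By Lemma \ref{upper}(iii), $\|w\|\leq1+3m_j/n_j$. Since $w=Q_jw$, the first inequality in \eqref{tails} yields
\[\|[T_a]\|\leq\|T_a(I-H)\|\leq2^{(\deg a)/(j+1)}\|a\|\Big(1+\frac{3m_j}{n_j}\Big)+2\e\|a\|_{\LL(Z)}.\]
Let $\e\to0$ and then $j\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{a}]
The space $X$ is separable, and it is reflexive by Proposition \ref{reflexive}. By Proposition \ref{isometry}, $a\mapsto[T_a]$ extends to an isometric unital homomorphism $\Phi:A\to\Cal(X)$.

Let $T\in\LL(X)$. By Theorem \ref{dense} there are $b_k\in A_0$ with $\beta(T-T_{b_k})\to0$. Since $\|b_k-b_l\|=\beta(T_{b_k}-T_{b_l})$, the sequence $(b_k)_k$ converges to some $b\in A$. Viewing $\beta$ as a norm on $\Cal(X)$, by Proposition \ref{betanorm}, we get
\[\beta([T]-\Phi(b))\leq\beta(T-T_{b_k})+\|b_k-b\|\longrightarrow0.\]
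Hence $[T]=\Phi(b)$, so $\Phi$ is onto. This proves (ii), and (i) follows from it.
\end{proof}

\section{Consequences and the nonseparable case}\label{conseq}

\begin{corollary}\label{examples}
Each of the following is isometrically isomorphic to the Calkin algebra of a separable reflexive Banach space.
\begin{itemize}
\item[(i)] Every separable unital $C^*$-algebra, for example $C(K)$ with $K$ compact and metrizable, the CAR algebra, the Cuntz algebras, and the full and reduced $C^*$-algebras of countable groups.
\item[(ii)] The convolution algebra $\ell_1(S)$ of every countable monoid $S$.
\item[(iii)] The algebra $\K I+\mathcal{K}(Y)$, for every nonzero Banach space $Y$ with separable dual.
\end{itemize}
Moreover, every nonzero separable Banach space is isomorphic, as a Banach space, to a Calkin algebra.
\end{corollary}

\begin{proof}
The listed algebras are separable and unital. For the last statement, give a closed hyperplane of the space the zero product and adjoin a unit.
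\end{proof}

Parts (i) and (ii) answer, for separable algebras, the questions on $C^*$-algebras and semigroup algebras in \cite[Section 9]{M}. Part (iii) answers the questions on the unitizations of $\mathcal{K}(\ell_p)$, $1<p<\infty$, in \cite[Problems 2 and 3]{MP}.

We turn to Theorem \ref{b}. The idea of using algebraic relations to produce an operator from a nonseparable space into $\ell_1$ comes from \cite{AA}. There, separable spaces are excluded by the size of the algebra. We exclude them by the boundedness theorem \cite[Theorem 31.1]{K}: \emph{a well founded analytic relation on a Polish space has countable rank.}

\begin{proof}[Proof of Theorem \ref{b}]
Partition $\N$ into infinite sets $N_n$, $n\in\N$. Let $u_n\in\LL(\ell_1)$ be an isometry onto $\ell_1(N_n)$. Let $v_n$ be the restriction to $N_n$ followed by the inverse of $u_n$. Then
\[v_nu_m=\de_{nm}I,\qquad\Big\|\sum_nc_nv_n\Big\|\leq\|c\|_\infty\]
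for finitely supported scalar sequences $c$. Let $e$ be the projection onto the first coordinate of $\ell_1$. Let $D$ be the closed unital algebra generated by $e$ and all the $u_n$ and $v_n$. It is separable, and $eDe=\K e$.

Let $\T$ be the set of nonempty finite strictly decreasing sequences of ordinals below $\kappa$, ordered by extension. It has cardinality $\kappa$ and no infinite chains, and a node with last term $\alpha$ has rank $\alpha$. Let $\mathcal{J}$ be the completion of the finitely supported functions $x:\T\to D$ under the norm
\[\|x\|=\sup\Big\{\sum_{\nu\in\mathcal{A}}\|x(\nu)\|:\ \mathcal{A}\subset\T\text{ is an antichain}\Big\}.\]
Its members are functions that vanish at infinity. Identify $D$ with the constant functions. Equip $A_\kappa=D\oplus\mathcal{J}$ with the pointwise product and the norm $\|b+x\|=\|b\|+\|x\|$. This is a unital Banach algebra of density $\kappa$. Suppose that $\Phi:A_\kappa\to\Cal(X)$ is a Banach algebra isomorphism for some Banach space $X$, and fix $C>\|\Phi\|$.

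\emph{Case 1: $X$ is not separable.} Choose lifts $U_n$ and $V_n$ of $\Phi(u_n)$ and $\Phi(v_n)$, with $\|U_n\|\leq C$. Consider the finitely supported sequences $c$ with $\|c\|_\infty\leq1$ whose entries have rational real and imaginary parts. For each of them choose a compact operator $K_c$ with $\|\sum_nc_nV_n-K_c\|\leq C$. The ranges of the countably many compact operators $K_c$ and $V_nU_m-\de_{nm}I$ span a separable subspace. Choose $f\in X^*$ that vanishes on this subspace, and $x_0\in X$ with $f(x_0)=1$. Then
\[\sum_n|f(V_nx)|\leq C\|f\|\|x\|\quad(x\in X),\qquad f(V_nU_mx_0)=\de_{nm}.\]
So $Qx=(f(V_nx))_n$ defines a bounded operator $Q:X\to\ell_1$. The operator $R:\ell_1\to X$ that sends the $m$-th unit vector to $U_mx_0$ satisfies $QR=I$.

For $c\in\ell_\infty$ let $M_c\in\LL(\ell_1)$ multiply the coordinates in $N_n$ by $c_n$. For every $K\in\mathcal{K}(X)$,
\[\|Q\|\|R\|\,\|RM_cQ+K\|\geq\|M_c+QKR\|\geq\|c\|_\infty.\]
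Hence $\ell_\infty$ embeds into $\Cal(X)$, and so into $A_\kappa$, as a Banach space. Every separable subspace of $A_\kappa$ lies in a separable complemented one, obtained by restricting the $\mathcal{J}$-component to a countable subset of $\T$. By Sobczyk's theorem every copy of $c_0$ in $A_\kappa$ is therefore complemented. This contradicts Phillips' theorem that $c_0$ is not complemented in $\ell_\infty$.

\emph{Case 2: $X$ is separable.} With the strong operator topology, the ball $\mathbb{B}=\{T\in\LL(X):\|T\|\leq C\}$ is a Polish space. Composition is continuous on bounded sets. The compact operators form a Borel subset of any ball, since total boundedness can be tested on countable dense sets.

Let $\Sigma$ be the set of finite sequences $(R_1,\ldots,R_n)$ in $\mathbb{B}$ such that:
\begin{itemize}
\item[(a)] the elements $\Phi^{-1}[R_k]$ are nonzero, pairwise orthogonal idempotents of $eA_\kappa e$;
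\item[(b)] each partial sum $R_1+\cdots+R_k$ is a compact perturbation of a member of $\mathbb{B}$.
\end{itemize}
Fix a lift $\tilde e$ of $\Phi(e)$. Condition (a) says that $R_kR_l-\de_{kl}R_k$ and $\tilde eR_k\tilde e-R_k$ are compact and that $R_k$ is not, so it is Borel. Condition (b) is analytic. Thus proper extension within $\Sigma$ is an analytic relation on the Polish space $\bigsqcup_n\mathbb{B}^n$.

This relation is well founded. Otherwise $eA_\kappa e$ would contain an infinite sequence of nonzero orthogonal idempotents with bounded partial sums. The idempotents of $eA_\kappa e$ have the form $\mathbf{1}_Se$, with $S\subset\T$ finite or cofinite. In an infinite orthogonal sequence all the sets $S$ must be finite. For finite $S$, the norm of $\mathbf{1}_Se$ is the largest size of an antichain in $S$. The union of the sets would therefore be infinite and contain no infinite antichain. By Ramsey's theorem it would contain an infinite chain, which is impossible.

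By the boundedness theorem the relation has countable rank. On the other hand, choose a lift $R_\nu\in\mathbb{B}$ of $\Phi(\mathbf{1}_{\{\nu\}}e)$ for every $\nu\in\T$. We have $\|\mathbf{1}_Se\|=1$ for every nonempty chain $S$. So for $\nu$ of length $n$, the sequence $(R_{\nu|1},\ldots,R_{\nu|n})$ belongs to $\Sigma$. This map from $\T$ to $\Sigma$ preserves proper extension. The rank of the relation is then at least $\kappa$, a contradiction.
\end{proof}

Theorems \ref{a} and \ref{b} show that, for an infinite cardinal $\kappa$, all unital Banach algebras of density at most $\kappa$ are Calkin algebras if and only if $\kappa=\aleph_0$. They do not classify the nonseparable Calkin algebras, many examples of which are given in \cite{LS1,LS2}. The algebras $A_\kappa$ are not commutative, and we have not been able to decide the following.

\begin{qst}
Is $C(K)$ a Calkin algebra for every compact Hausdorff space $K$?
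\end{qst}

The operators $\tau_s$ show that $X_A$ has the metric compact approximation property. We do not know whether it has the approximation property.

\begin{qst}
Is every separable unital Banach algebra the Calkin algebra of a space with a Schauder basis, or even of a $\mathcal{L}_\infty$-space?
\end{qst}

\end{document}
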